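\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator*{\res}{res}
\DeclareMathOperator{\Ind}{Ind}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fP}{\mathfrak P}
\newcommand{\e}{\varepsilon}
\newcommand{\abs}[1]{\left\lvert #1\right\rvert}

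\title[Quartic fields with given cubic resolvent]{Central values of zeta functions of quartic fields with given cubic resolvent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Quartic fields with a given cubic resolvent correspond to a group of quadratic Hecke characters that has only about $X^{1/2}$ members of conductor up to $X$. We prove a lower bound for a weighted first moment of central values in groups of this size. It follows that every cubic field is the resolvent of at least $X^{1/3-\e}$ quartic fields $K$ of discriminant at most $X$ with $\zeta_K(1/2)<0$. In particular, $\zeta_K(1/2)\neq0$ for infinitely many $A_4$-fields. We also prove non-vanishing for ring class characters of any fixed order.
\end{abstract}
\maketitle

\section{Introduction}

A basic question about the zeta function of a number field $K$ is whether it vanishes at $s=1/2$. Armitage \cite{Ar} and Fr\"ohlich \cite{Fr} showed that a root number can force it to vanish. By a conjecture of Serre (see \cite[\S1]{SST}), an irreducible Artin $L$-function over $\Q$ vanishes at $1/2$ for no other reason. Non-vanishing is known for infinitely many quadratic fields by Jutila \cite{Ju}, and for a positive proportion of them by Soundararajan \cite{So}. Baier and Young \cite{BY} treated cyclic cubic fields, and Shankar, S\"odergren and Templier \cite{SST} proved that $\zeta_K(1/2)<0$ for infinitely many non-Galois cubic fields. In degree four, Durlanik obtained non-vanishing for Artin $L$-functions attached to $D_4$-fields; see \cite{Ah}.

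Here we consider quartic fields without a quadratic subfield, and we prescribe their cubic resolvent. Let $K/k$ be a quartic extension of number fields with Galois group $A_4$ or $S_4$, and write $\zeta_K(s)=\zeta_k(s)L(s,\rho_K)$. The representation $\rho_K$ is irreducible of dimension three and has root number $1$. To our knowledge, it was not known for any cubic resolvent that $L(1/2,\rho_K)\neq0$ infinitely often. For $A_4$-fields this was open even when the resolvent is allowed to vary.

\begin{theorem}\label{quartic}
Let $E/k$ be a cubic extension of number fields, let $S$ be a finite set of places of $k$, and let $\e>0$. There is $c>0$ such that, for all large $X$, at least $X^{1/3-\e}$ non-isomorphic quartic extensions $K/k$ with discriminant of norm at most $X$ have the following properties:
\begin{enumerate}
\item The cubic resolvent of $K$ is $E$. The Galois group is $A_4$ if $E/k$ is Galois, and $S_4$ otherwise.
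\item For every $v\in S$ we have $K\otimes_k k_v\cong k_v\times(E\otimes_k k_v)$.
\item $L(1/2,\rho_K)\geq c\log X$.
\end{enumerate}
If $k=\Q$, these fields satisfy $\zeta_K(1/2)\leq-c\log X$.
\end{theorem}

The representation $\rho_K$ is induced from a quadratic Hecke character of $E$ that is trivial on the ideles $\A_k^\times$; see \cite{CT} and Section~\ref{sec:quartic}. For a Hecke character $\chi$ we write $L(s,\chi)$ for its primitive $L$-function and $C(\chi)$ for the absolute norm of its conductor. Theorem~\ref{quartic} is a consequence of the next result.

\begin{theorem}\label{characters}
Let $E/k$ be an extension of number fields of degree at least two, and let $\ell\geq2$ be an integer. Assume that $\ell=2$ or $[E:k]=2$. Put $\alpha=1/3$ if $\ell=2$, and $\alpha=1/4$ otherwise. Let $S$ be a finite set of places of $k$, and let $\e>0$. There is $c>0$ such that, for all large $X$, at least $X^{\alpha-\e}$ Hecke characters $\chi$ of $E$ of order $\ell$ are trivial on $\A_k^\times$, are trivial on $E_w^\times$ for all $w$ above $S$, and satisfy
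\[
C(\chi)\leq X,\qquad L(1/2,\chi)\geq c\log X.
\]
\end{theorem}

The analytic part of the proof uses little beyond the group structure of the family. Let $\cH$ be a group of Hecke characters of $E$ of finite order, all trivial at the archimedean places and all of squarefree conductor. We call $\cH$ \emph{admissible} if one of the following holds:
\begin{enumerate}
\item[(a)] $\chi^2=1$ for all $\chi\in\cH$.
\item[(b)] There is a subfield $F$ with $[E:F]=2$ such that every $\chi\in\cH$ is trivial on $\A_F^\times$ and has conductor prime to the discriminant of $E/F$.
\end{enumerate}

\begin{theorem}\label{groups}
Let $\cH$ be admissible. Suppose that, for some $\theta<1$, there are arbitrarily large $X$ with
\[
\#\{\chi\in\cH:C(\chi)\leq X\}\geq X^{1/2}(\log X)^{-\theta}.
\]
Then $L(1/2,\chi)>0$ for infinitely many $\chi\in\cH$.
\end{theorem}

\begin{remark}
Double Dirichlet series give moments and non-vanishing in families of $\ell$-th power residue symbols, see \cite{FHL, BGL, DIPP}. Those families have $\gg X$ members of conductor up to $X$. The family in Theorem~\ref{quartic} has only about $X^{1/2}$ members \cite{CT}, and this is also the length of the approximate functional equation. Suppose that one sums each Dirichlet coefficient over the family and obtains square-root cancellation. The resulting error is still $X^{1/2+\e}$, which exceeds the expected main term $X^{1/2}\log X$.
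\end{remark}

\begin{remark}
Instead of estimating the error terms we determine their sign. We average over quotients $\chi\overline{\chi'}$ of characters of conductor about $X^{1/2}$. With suitable correction polynomials and weights, every term of the approximate functional equation becomes a positive semidefinite kernel in $(\chi,\chi')$, so the terms that we cannot evaluate may be dropped. The cost is the diagonal $\chi=\chi'$, which is smaller than the main term by a logarithm.

The closest earlier argument is the proof by Jiang, Lau and Tang \cite{JLT} of the quadratic large sieve inequality over $\Q$ without the factor $(MN)^\e$. They also alter the local factors at common primes so as to retain both the functional equation and positivity, and the Gaussian identity in Lemma~\ref{gaussian} is theirs. Their weight removes the central value and yields an upper bound, whereas ours keeps it and yields a lower bound. Correction polynomials come from the theory of multiple Dirichlet series \cite{BFH}. For the semidefiniteness of Rankin--Selberg coefficients see \cite{LP}. Discarding non-negative terms to obtain a lower bound is familiar from the resonance method \cite{Ai}.
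\end{remark}

\begin{remark}
For $[E:k]=2$ and $\ell\geq3$, Theorem~\ref{characters} concerns ring class characters, or equivalently two-dimensional Artin representations with dihedral image of order $2\ell$. The case $k=\Q$, $\ell=3$ shows that $\zeta_K(1/2)<0$ for infinitely many cubic fields with any given quadratic resolvent, for instance for infinitely many pure cubic fields. These families have density zero among those considered in \cite{SST}.

If $N$ is the Galois closure of an $A_4$-quartic field $K$, then $\zeta_N(s)=\zeta_E(s)L(s,\rho_K)^3$. By \cite{BY} we can choose $E$ with $\zeta_E(1/2)<0$. Hence $\zeta_N(1/2)<0$ for infinitely many Galois fields $N$ with group $A_4$.
\end{remark}

\begin{remark}
Theorem~\ref{groups} is false if the exponent $1/2$ is replaced by $1/8$. Let $E$ be one of Fr\"ohlich's quaternion fields, whose two-dimensional representation $\rho$ has root number $-1$. Let $\Delta$ run over the positive fundamental discriminants that are squares of $p$-adic units for all $p$ dividing $2\operatorname{disc}(E)$. Then $\rho\otimes\chi_\Delta$ has root number $-1$, so $L(1/2,\chi_\Delta\circ N_{E/\Q})=0$, and $C(\chi_\Delta\circ N_{E/\Q})=\Delta^8$.

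Our method gives neither an asymptotic formula nor a positive proportion. It also allows only the local conditions stated above. In particular, it does not produce totally complex quartic fields over $\Q$.
\end{remark}

\begin{remark}
Section~\ref{sec:series} contains the lower bound for the first moment and the proof of Theorem~\ref{groups}. In Section~\ref{sec:family} we construct the set of characters to which this bound is applied. Theorems~\ref{characters} and~\ref{quartic} are proved in Section~\ref{sec:values}. The appendix contains a fourth moment estimate, which is needed only to pass from the exponent $1/4$ to $1/3$.
\end{remark}

\section{A matrix of Dirichlet series}\label{sec:series}

In this section $\cH$ is a fixed admissible group, and implied constants may depend on $E$. In case (a) we put $F=E$. In both cases we put $d=[E:F]\in\{1,2\}$. The letter $\fq$ denotes a prime of $F$, and $N$ is the absolute norm of an ideal in the field to which it belongs. The value of a character at an ideal always refers to the associated primitive character.

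In case (b) the non-trivial automorphism of $E/F$ sends $\chi$ to $\overline\chi$, because $\chi$ is trivial on norms. Thus $\chi$ is ramified at all primes above $\fq$ or at none. In both cases it follows that $L(1/2,\chi)$ is real, and that
\begin{equation}\label{conductor}
C(\chi)=\prod_{\fq\in T(\chi)}N\fq^{d},
\end{equation}
where $T(\chi)$ is the set of primes of $F$ above which $\chi$ ramifies. We put
\[
P(\chi)=\prod_{\fq\in T(\chi)}(1+N\fq^{-1}).
\]
For an integral ideal $\fb$ of $F$ let $\fb^*=(\fb\cO_E)^{2/d}$, so that $N\fb^*=N\fb^2$. Admissibility shows that, for every $\chi\in\cH$,
\begin{equation}\label{trivial-ideals}
\chi(\fb^*)=\begin{cases}1,&\text{if no prime of $T(\chi)$ divides $\fb$,}\\0,&\text{otherwise.}\end{cases}
\end{equation}

\subsection{Correction polynomials and the functional equation}
Let $E$ have $r_1$ real and $r_2$ complex places, and let
\[
\gamma(s)=\abs{\operatorname{disc}(E)}^{s/2}\big(\pi^{-s/2}\Gamma(s/2)\big)^{r_1}\big((2\pi)^{-s}\Gamma(s)\big)^{r_2}.
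\]
Every $\chi\in\cH$ has root number $1$. In case (a) this holds because $L(s,\chi)$ is a Dedekind zeta function or a quotient of two. In case (b), class field theory shows that $\chi$ is trivial on the image of the transfer from the absolute Galois group of $F$. Hence $\Ind_E^F\chi$ is conjugate to a representation into the real orthogonal group $O(2)$. Real representations have root number $1$ by the theorem of Fr\"ohlich and Queyrut \cite{FQ}.

Therefore $C(\chi)^{s/2}\gamma(s)L(s,\chi)$ is invariant under $s\mapsto1-s$. It is entire if $\chi\neq1$, and has simple poles at $0$ and $1$ if $\chi=1$. Away from these poles it is bounded in vertical strips.

The conductor of $\chi\overline{\chi'}$ drops at the primes where both characters ramify, and we compensate for this as follows. Let $a_\fq(\chi,\chi')=1$ if $\fq\in T(\chi)\cap T(\chi')$. Let $b_\fq(\chi,\chi')=1$ if, in addition, $\chi$ and $\chi'$ agree on the local units above $\fq$. In all other cases these numbers are $0$. We define
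\begin{align*}
D(s,\chi,\chi')&=\prod_\fq\big(1+a_\fq(\chi,\chi')N\fq^{1-2s}\big)^{d-1}\big(1+b_\fq(\chi,\chi')N\fq^{1-2s}\big),\\
Z(s,\chi,\chi')&=D(s,\chi,\chi')L(s,\chi\overline{\chi'}).
\end{align*}
The divisor bound gives
\begin{equation}\label{D-bound}
1\leq D(1/2,\chi,\chi')\ll_\e C(\chi)^\e.
\end{equation}

\begin{lemma}\label{functional-equation}
The function $(C(\chi)C(\chi'))^{s/2}\gamma(s)Z(s,\chi,\chi')$ is invariant under $s\mapsto1-s$.
\end{lemma}

\begin{proof}
Put $e_\fq=(d-1)a_\fq+b_\fq$, so that $D(s,\chi,\chi')=\prod_\fq(1+N\fq^{1-2s})^{e_\fq}$. We claim that
\[
C(\chi)C(\chi')=C(\chi\overline{\chi'})\prod_\fq N\fq^{2e_\fq},
\]
and check this at each $\fq$ using \eqref{conductor}. If $a_\fq=0$, there is nothing to prove. If $b_\fq=1$, then $\chi\overline{\chi'}$ is unramified above $\fq$ and $e_\fq=d$. The remaining case is $a_\fq=1$, $b_\fq=0$. It does not occur in case (a), since the multiplicative group of a finite field has at most one character of order two. In case (b) the character $\chi\overline{\chi'}$ is then ramified above $\fq$, and $e_\fq=1$. This proves the claim. The lemma follows, because $N\fq^{s}(1+N\fq^{1-2s})=N\fq^s+N\fq^{1-s}$.
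\end{proof}

\subsection{An approximate functional equation}
For $x>0$ let
\[
V(x)=\frac1{2\pi i}\int_{(1)}\frac{\gamma(1/2+s)}{\gamma(1/2)}e^{s^2}x^{-s}\frac{ds}{s}.
\]
By Euler's integral for the Gamma function there is a probability measure $\nu$ on $(0,\infty)$ with $\gamma(1/2+s)/\gamma(1/2)=\int y^s\,d\nu(y)$ for $\Re(s)\geq0$. Put $V_0(x)=\nu((x,\infty))$. Comparing Mellin transforms we find
\begin{equation}\label{V-convolution}
V(x)=\frac1{2\sqrt\pi}\int_\R e^{-(\log x-t)^2/4}V_0(e^t)\,dt.
\end{equation}
In particular $V$ is positive and non-increasing. Moving the contour to the right gives $V(x)\ll_Ax^{-A}$ for every $A>0$.

We expand the correction polynomial as a finite sum over ideals of $F$,
\[
D(s,\chi,\chi')=\sum_{\fd}c_\fd(\chi,\chi')N\fd^{-2s},\qquad c_{(1)}=1.
\]
With $\fa$ running over the integral ideals of $E$, we put
\begin{equation}\label{I-definition}
I(\chi,\chi')=\sum_{\fa,\fd}\frac{c_\fd(\chi,\chi')\,(\chi\overline{\chi'})(\fa)}{N\fa^{1/2}N\fd}\,
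V\!\left(\frac{N\fa\,N\fd^2}{\sqrt{C(\chi)C(\chi')}}\right).
\end{equation}

\begin{lemma}\label{afe}
If $\chi\neq\chi'$, then $Z(1/2,\chi,\chi')=2I(\chi,\chi')$. Moreover,
\[
I(\chi,\chi)\ll C(\chi)^{1/2}P(\chi)^2.
\]
\end{lemma}

\begin{proof}
We have $I(\chi,\chi')=\frac1{2\pi i}\int_{(1)}\Phi(s)\,ds$, where
\[
\Phi(s)=(C(\chi)C(\chi'))^{s/2}\,\frac{\gamma(1/2+s)}{\gamma(1/2)}\,Z(1/2+s,\chi,\chi')\,\frac{e^{s^2}}{s}.
\]
By Lemma~\ref{functional-equation} the function $\Phi$ is odd. Moving the contour to $\Re(s)=-1$ therefore shows that $2I(\chi,\chi')$ is the sum of the residues of $\Phi$. If $\chi\neq\chi'$, the only possible pole is at $s=0$, and the first claim follows. If $\chi=\chi'$, there are also poles at $s=\pm1/2$, with equal residues. Hence
\[
I(\chi,\chi)=\frac12D(1/2,\chi,\chi)\zeta_E(1/2)+2e^{1/4}C(\chi)^{1/2}\frac{\gamma(1)}{\gamma(1/2)}D(1,\chi,\chi)\res_{s=1}\zeta_E(s).
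\]
The second claim follows from \eqref{D-bound} and $D(1,\chi,\chi)=P(\chi)^d$.
\end{proof}

\subsection{Positivity}
We call a function on $\cH\times\cH$ a \emph{positive kernel} if its restriction to $\cA\times\cA$ is a positive semidefinite matrix for every finite $\cA\subset\cH$. Functions of the form $f(\chi)\overline{f(\chi')}$ are positive kernels. So are sums and integrals of positive kernels with non-negative weights, and, by Schur's product theorem, pointwise products of positive kernels. In particular, the indicator function of an equivalence relation is a positive kernel.

\begin{lemma}\label{coefficients}
For all $\fa$ and $\fd$, the functions $(\chi\overline{\chi'})(\fa)$ and $c_\fd(\chi,\chi')$ are positive kernels.
\end{lemma}

\begin{proof}
Let $\fP$ be a prime of $E$, and fix a uniformizer $\varpi$ of $E_\fP$. Then $(\chi\overline{\chi'})(\fP)$ equals $\chi(\varpi)\overline{\chi'(\varpi)}$ if $\chi$ and $\chi'$ agree on $\cO_\fP^\times$, and is $0$ otherwise. This is a product of two positive kernels. The claim for general $\fa$ follows by complete multiplicativity.

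The function $a_\fq$ has the form $f(\chi)\overline{f(\chi')}$, and $b_\fq$ is the product of $a_\fq$ and the indicator function of an equivalence relation. Finally, $c_\fd$ is a polynomial in the $a_\fq$ and $b_\fq$ with non-negative coefficients.
\end{proof}

The weight in \eqref{I-definition} couples the two conductors. We separate them by the device of \cite[Lemma~2.4]{JLT}. Put $u=\frac12\log C(\chi)$, $u'=\frac12\log C(\chi')$, and
\[
g(\chi,\chi')=e^{-(u-u')^2/4}.
\]

\begin{lemma}\label{gaussian}
For every $n>0$, the function $g(\chi,\chi')V\big(n/\sqrt{C(\chi)C(\chi')}\big)$ is a positive kernel.
\end{lemma}

\begin{proof}
We substitute $t=\log n-2y$ in \eqref{V-convolution} and use the identity
\[
(u+u'-2y)^2+(u-u')^2=2(u-y)^2+2(u'-y)^2.
\]
The function then becomes
\[
\frac1{\sqrt\pi}\int_\R V_0(ne^{-2y})\,e^{-(u-y)^2/2}\,e^{-(u'-y)^2/2}\,dy,
\]
and $V_0\geq0$.
\end{proof}

\subsection{A lower bound for the first moment}

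\begin{proposition}\label{moment}
There are constants $c_1,c_2>0$, depending only on $E$, with the following property. Let $Q\geq2$, and let $\cA\subset\cH$ be a set of characters with $Q<C(\chi)\leq4Q$ and $P(\chi)\leq P$. Then
\begin{equation}\label{lower-bound}
\sum_{\substack{\chi,\chi'\in\cA\\\chi\neq\chi'}}g(\chi,\chi')D(1/2,\chi,\chi')L(1/2,\chi\overline{\chi'})
\geq c_1\frac{\abs{\cA}^2\log Q}{P^2}-c_2\abs{\cA}Q^{1/2}P^2.
\end{equation}
\end{proposition}

\begin{proof}
By Lemma~\ref{afe} the left-hand side equals
\[
2\sum_{\chi,\chi'\in\cA}g(\chi,\chi')I(\chi,\chi')+O(\abs{\cA}Q^{1/2}P^2).
\]
We insert the absolutely convergent series \eqref{I-definition} and interchange the summations. For fixed $(\fa,\fd)$ the summand is a positive kernel, by Lemmas~\ref{coefficients} and~\ref{gaussian}. Its sum over $\cA\times\cA$ is therefore non-negative. We keep only the terms with $\fd=(1)$ and $\fa=\fb^*$, where $N\fb\leq Q^{1/2}$. For these we have $V\geq V(1)$ and $g\geq e^{-(\log2)^2/4}$. By \eqref{trivial-ideals} we obtain
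\[
\sum_{\chi,\chi'\in\cA}g(\chi,\chi')I(\chi,\chi')\gg\sum_{\chi,\chi'\in\cA}\ \sum_{\substack{N\fb\leq Q^{1/2}\\\fq\nmid\fb\text{ for }\fq\in T(\chi)\cup T(\chi')}}\frac1{N\fb}.
\]
The inner sum is at least
\[
\prod_{\fq\in T(\chi)\cup T(\chi')}(1-N\fq^{-1})\sum_{N\fb\leq Q^{1/2}}\frac1{N\fb}\gg\frac{\log Q}{P^2},
\]
which proves \eqref{lower-bound}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{groups}]
Fix $\theta'$ with $\theta<\theta'<1$, and let $\cA_Q$ be the set of $\chi\in\cH$ with $Q<C(\chi)\leq4Q$. There are arbitrarily large $Q$ with $\abs{\cA_Q}\geq Q^{1/2}(\log Q)^{-\theta'}$. Otherwise the counting function of $\cH$ would be $O(X^{1/2}(\log X)^{-\theta'})$, contrary to the hypothesis. By Mertens' estimate we may take $P\ll\log\log Q$. For large $Q$ of this kind, the right-hand side of \eqref{lower-bound} then exceeds $\abs{\cA_Q}^2$.

A given character is the quotient of at most $\abs{\cA_Q}$ pairs. If only finitely many central values were positive, then by \eqref{D-bound} the left-hand side would be at most $O(\abs{\cA_Q}Q^\e)$. This is a contradiction.
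\end{proof}

\section{Characters that are trivial on the base field}\label{sec:family}

Let $E/k$, $\ell$ and $S$ be as in Theorem~\ref{characters}. From now on implied constants may depend on these data. Enlarging $S$ only strengthens the theorem. We may therefore assume that $S$ contains the archimedean places, the primes dividing $\ell$ and the primes that ramify in $E$, and that the rings of $S$-integers $\cO_{k,S}$ and $\cO_{E,S}$ have class number one.

Let $\cG$ be the group of Hecke characters $\chi$ of $E$ with $\chi^\ell=1$ that are trivial on $\A_k^\times$ and on $E_S^\times=\prod_{w\mid S}E_w^\times$. These characters are tamely ramified, so $\cG$ is admissible. We regard it as an instance of case (a) if $\ell=2$, and of case (b) with $F=k$ otherwise.

\subsection{Local description}
Let $U=\prod_{\fP\nmid S}\cO_\fP^\times$. Let $\Lambda$ be the group of continuous characters $\lambda$ of $U$ with $\lambda^\ell=1$ that are trivial on $U_k=\prod_{\fp\notin S}\cO_\fp^\times$. We write $C(\lambda)$ for the product of $N\fP$ over the primes at which $\lambda$ is non-trivial.

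\begin{lemma}\label{finite-index}
Restriction to $U$ identifies $\cG$ with a subgroup of finite index in $\Lambda$.
\end{lemma}

\begin{proof}
By the choice of $S$ we have $\A_E^\times=E^\times(E_S^\times\times U)$ and $\A_k^\times=k^\times(k_S^\times\times U_k)$. Moreover $E^\times\cap(E_S^\times\times U)=\cO_{E,S}^\times$. Hence restriction is injective, and its image consists of the $\lambda$ that are trivial on $\cO_{E,S}^\times$. This group of units is finitely generated, so it has only finitely many characters of order dividing $\ell$.
\end{proof}

We fix representatives for $\Lambda/\cG$. Let $S'$ consist of $S$ and the primes of $k$ above which some representative is non-trivial. For $\fp\notin S'$, we call $\lambda\in\Lambda$ \emph{elementary at $\fp$} if it has order $\ell$, is non-trivial only above $\fp$, and satisfies $C(\lambda)=N\fp^2$. Let $w(\fp)$ be the number of such characters, and put $w(\fp)=0$ for $\fp\in S'$.

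\begin{lemma}\label{chebotarev}
The function $w$ is bounded, and there is an integer $b\geq1$ such that
\[
\sum_{N\fp\leq x}w(\fp)=\frac{bx}{\log x}+O\!\left(\frac{x}{(\log x)^2}\right).
\]
\end{lemma}

\begin{proof}
Let $\fp\notin S'$ and $q=N\fp$. An elementary character is non-trivial either at two primes of degree one over $\fp$, or at one prime of degree two. In the first case it has the form $(\psi,\overline\psi)$, where $\psi$ is a character of $\mathbb F_q^\times$ of order $\ell$. Each pair of such primes thus contributes $\varphi(\ell)$ characters if $q\equiv1\pmod\ell$, and none otherwise. In the second case it is a character of order $\ell$ of the cyclic group $\mathbb F_{q^2}^\times/\mathbb F_q^\times$. Each such prime contributes $\varphi(\ell)$ characters if $q\equiv-1\pmod\ell$, and none otherwise.

Consider triples $(\sigma,\tau,\xi)$, where $\sigma\neq\tau$ are $k$-embeddings of $E$ into $\overline k$ and $\xi$ is a primitive $\ell$-th root of unity. Let $\Omega$ be the set obtained by identifying $(\sigma,\tau,\xi)$ with $(\tau,\sigma,\xi^{-1})$. A Frobenius element at $\fp$ fixes the class of a triple in exactly two cases: it fixes $\sigma$ and $\tau$ and $\xi^q=\xi$, or it exchanges them and $\xi^q=\xi^{-1}$. Hence $w(\fp)$ is the number of its fixed points on $\Omega$. The lemma follows from Chebotarev's theorem for a fixed extension and Burnside's lemma, with $b$ equal to the number of Galois orbits on $\Omega$.
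\end{proof}

\subsection{A set of characters}
Proposition~\ref{moment} gains only one logarithm, so we have to count without losing one.

\begin{proposition}\label{test-set}
Fix $0<\delta\leq1/10$. For all large $R$ there are $\lambda_0\in\Lambda$ with $C(\lambda_0)\ll1$, and sets $\cM\subset\Lambda$ and $\cA\subset\cG$, with the following properties. The implied constants may depend on $\delta$.
\begin{enumerate}
\item\label{shape} Every $\chi\in\cA$ has the form $\overline{\lambda_0}\mu\lambda$, where $\mu\in\cM$, the character $\lambda$ is elementary at a prime $\fp_\chi$ with $N\fp_\chi>R^{1-\delta}$, and $R^2<C(\mu\lambda)\leq4R^2$.
\item\label{small} $\abs{\cM}\ll R^{2\delta}$, and $C(\mu)\leq R^{2\delta}$ for all $\mu\in\cM$.
\item\label{size} $\abs{\cA}\gg R$. With $Q=C(\lambda_0)R^2$, every $\chi\in\cA$ satisfies $Q<C(\chi)\leq4Q$ and $P(\chi)\ll1$.
\item\label{weights} $\sum_{\chi,\chi'\in\cA}D(1/2,\chi,\chi')\ll\abs{\cA}^2$.
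\end{enumerate}
\end{proposition}

\begin{proof}
Let $z=R^\kappa$, where $0<\kappa\leq\delta$ will be chosen below. Consider all products $\mu$ of elementary characters at distinct primes of norm at most $z$, including the empty product. We write $\fp\mid\mu$ if $\fp$ occurs in $\mu$, and put $m(\mu)=C(\mu)^{1/2}=\prod_{\fp\mid\mu}N\fp$. By Lemma~\ref{chebotarev},
\[
\Pi:=\sum_\mu\frac1{m(\mu)}=\prod_{N\fp\leq z}\left(1+\frac{w(\fp)}{N\fp}\right)\asymp(\log z)^b.
\]
We give $\mu$ the probability $\mathbf P(\mu)=1/(\Pi\,m(\mu))$. The events $\fp\mid\mu$ are then independent, and have probabilities $w(\fp)/(N\fp+w(\fp))\ll N\fp^{-1}$. It follows that the expectation of $\log m(\mu)$ is $O(\log z)$, and that of $\sum_{\fp\mid\mu}N\fp^{-1}$ is $O(1)$. By Markov's inequality we can fix $\kappa$ small and $B$ large so that
\[
\cM=\Big\{\mu: m(\mu)\leq R^\delta,\ \sum_{\fp\mid\mu}N\fp^{-1}\leq B\Big\}
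\]
has probability at least $1/2$. Since $\abs{\cM}\leq R^\delta\Pi$, property \eqref{small} holds.

Let $\cA'$ be the set of products $\mu\lambda$, where $\mu\in\cM$ and $\lambda$ is elementary at a prime $\fp$ with $R<m(\mu)N\fp\leq2R$. Then $N\fp>R^{1-\delta}>z$, so these products are distinct. By Lemma~\ref{chebotarev}, the number of $\lambda$ belonging to a given $\mu$ is
\begin{equation}\label{fibres}
\asymp\frac{R}{m(\mu)\log R}=\frac{R\,\Pi}{\log R}\,\mathbf P(\mu).
\end{equation}
Therefore $\abs{\cA'}\asymp R\,\Pi/\log R\gg R$. By Lemma~\ref{finite-index} there is a representative $\lambda_0$ for which $\cA=\overline{\lambda_0}\cA'\cap\cG$ satisfies $\abs{\cA}\asymp\abs{\cA'}$. The conductors of $\lambda_0$ and $\mu\lambda$ are coprime, by the choice of $S'$. Properties \eqref{shape} and \eqref{size} follow.

Finally, let $\omega(\mu,\mu')$ be the number of primes $\fp$ that occur in both $\mu$ and $\mu'$. Each of them contributes a factor at most $4$ to $D(1/2,\chi,\chi')$. The characters $\lambda_0$ and $\lambda$ contribute a bounded factor. For independent $\mu$ and $\mu'$, the expectation of $4^{\omega(\mu,\mu')}$ is
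\[
\prod_{N\fp\leq z}\big(1+3\,\mathbf P(\fp\mid\mu)^2\big)\ll1.
\]
Together with \eqref{fibres} this bounds the sum in \eqref{weights} by $O((R\,\Pi/\log R)^2)=O(\abs{\cA}^2)$.
\end{proof}

\section{Central values}\label{sec:values}

\subsection{Hecke characters}

\begin{proof}[Proof of Theorem~\ref{characters}]
Define $R$ by $X=16R^4$, and let $\cA$ be the set from Proposition~\ref{test-set}. We have $\abs{\cA}\gg Q^{1/2}$ and $P(\chi)\ll1$. For large $X$, Proposition~\ref{moment} therefore gives
\begin{equation}\label{applied}
\sum_{\substack{\chi,\chi'\in\cA\\\chi\neq\chi'}}g(\chi,\chi')D(1/2,\chi,\chi')L(1/2,\chi\overline{\chi'})\geq c_3\abs{\cA}^2\log X
\end{equation}
with a constant $c_3>0$. The factor $\lambda_0$ cancels in $\chi\overline{\chi'}$, so all these quotients have $C(\chi\overline{\chi'})\leq X$. We remove two kinds of pairs from \eqref{applied}.

First, there are $O(\abs{\cA}R^{2\delta})$ pairs with $\fp_\chi=\fp_{\chi'}$, and they satisfy $C(\chi\overline{\chi'})\ll R^{2+4\delta}$. We apply \eqref{D-bound} and the convexity bound
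\begin{equation}\label{convexity}
L(1/2,\psi)\ll_\e C(\psi)^{1/4+\e}.
\end{equation}
These pairs contribute $O(\abs{\cA}R^{1/2+4\delta})$, which is $o(\abs{\cA}^2)$ because $\delta\leq1/10$.

Second, by Proposition~\ref{test-set}~\eqref{weights}, we can fix $c>0$ so small that any set of pairs with $L(1/2,\chi\overline{\chi'})<c\log X$ contributes at most $\frac12c_3\abs{\cA}^2\log X$.

The remaining pairs contribute $\gg\abs{\cA}^2\log X\gg R^2$. Let $\cN$ be the set of their quotients $\psi=\chi\overline{\chi'}$. The restriction of $\psi$ to the units above $\fp_\chi$ is elementary, so $\psi$ has order exactly $\ell$. Thus every member of $\cN$ has the properties required in the theorem.

The primes $\fp_\chi$ and $\fp_{\chi'}$ are the only primes of $k$ of norm greater than $R^{1-\delta}$ above which $\psi$ ramifies. Given $\psi$, there are consequently $O(R^{2\delta})$ choices for $\chi$, and $\chi'$ is then determined. Using \eqref{D-bound} once more, we conclude that
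\begin{equation}\label{mass}
\sum_{\psi\in\cN}L(1/2,\psi)\gg R^{2-3\delta}\gg X^{1/2-\delta}.
\end{equation}
By \eqref{convexity} this implies $\abs{\cN}\gg X^{1/4-2\delta}$. If $\ell=2$, then H\"older's inequality and Lemma~\ref{fourth} show that the left-hand side of \eqref{mass} is $O(\abs{\cN}^{3/4}X^{1/4+\delta})$. In that case $\abs{\cN}\gg X^{1/3-3\delta}$. The theorem follows on taking $\delta<\e/3$.
\end{proof}

\subsection{Quartic fields}\label{sec:quartic}
The passage from characters to quartic fields is classical, see \cite{CT}. We include the argument in order to keep track of the local conditions.

\begin{proof}[Proof of Theorem~\ref{quartic}]
Let $[E:k]=3$ and $\ell=2$, and enlarge $S$ as in Section~\ref{sec:family}. Let $\chi\in\cG$ be non-trivial. We view it as a Galois character and put $\rho=\Ind_E^k\chi$. In the usual basis $\rho$ acts by signed permutation matrices. The product of the three non-zero entries is the composite of $\chi$ with the transfer. It equals $1$, because the transfer corresponds to the inclusion $\A_k^\times\subset\A_E^\times$.

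Thus the image $G$ of $\rho$ lies in the group $W$ of signed permutation matrices with an even number of minus signs. The group $W$ permutes the four vectors $(\pm1,\pm1,\pm1)$ whose coordinates have product $1$. This identifies $W$ with $S_4$, and the diagonal matrices in $W$ with the Klein four-group $V_4$. The permutation representation on the four vectors is $1\oplus\rho$. The three coordinate axes correspond to the three ways of dividing the vectors into pairs.

By Lemma~\ref{finite-index}, $\chi$ ramifies at a prime outside $S$. Hence $\rho$ does not factor through the Galois closure of $E/k$, which means that $G\cap V_4\neq1$. An element of $G$ that permutes the axes cyclically also permutes the involutions of $V_4$ cyclically. Therefore $V_4\subset G$, and $G$ is $A_4$ or $S_4$ according as $E/k$ is Galois or not.

Let $K$ be the field fixed by the stabilizer of one of the four vectors. It is a quartic extension of $k$ with cubic resolvent $E$, and $\rho_K=\rho$. By inductivity and the conductor--discriminant formula,
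\[
L(s,\rho_K)=L(s,\chi),\qquad N\operatorname{disc}(K/k)=C(\chi)\,N\operatorname{disc}(E/k).
\]

Let $v\in S$. Since $\chi$ is trivial at all places above $v$, a decomposition group at $v$ acts by permutation matrices once the signs of some basis vectors are changed. It therefore fixes a vector with entries $\pm1$. Either this vector or its negative is one of our four. The stabilizer of that vector permutes the other three in the same way as it permutes the axes. Hence $K\otimes_kk_v\cong k_v\times(E\otimes_kk_v)$.

Finally, $\chi$ is a constituent of the restriction of $\rho_K$ to $E$, so at most three characters give the same $K$. We now apply Theorem~\ref{characters} with $X/N\operatorname{disc}(E/k)$ and $\e/2$ in place of $X$ and $\e$, and decrease $c$ if necessary. The assertion for $k=\Q$ follows from $\zeta(1/2)<-1$.
\end{proof}

\section{Appendix: A fourth moment bound}

The following lemma is a standard consequence of the quadratic large sieve. Over $\Q$ it is due to Heath-Brown \cite[Theorem~2]{HB}. We keep the notation of Section~\ref{sec:family}, with $\ell=2$.

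\begin{lemma}\label{fourth}
For every $\e>0$ we have
\[
\sum_{\substack{\chi\in\cG\\1<C(\chi)\leq X}}\abs{L(1/2,\chi)}^4\ll_\e X^{1+\e}.
\]
\end{lemma}

\begin{proof}
A star on a sum will restrict it to squarefree ideals of $E$ that are prime to $S$. The construction of Fisher and Friedberg, as described in \cite[\S2]{GL}, attaches to each such ideal $\fa$ a Hecke character $\chi_\fa$ with $\chi_\fa^2=1$, whose conductor agrees with $\fa$ outside $S$. Goldmakher and Louvel \cite[Theorem~1.1]{GL} proved an inequality whose dual form reads
\begin{equation}\label{large-sieve}
\sideset{}{^*}\sum_{N\fa\leq X}\Big|\sideset{}{^*}\sum_{N\fb\leq Y}\beta_\fb\,\chi_\fa(\fb)\Big|^2\ll_\e(XY)^\e(X+Y)\sideset{}{^*}\sum_{N\fb\leq Y}\abs{\beta_\fb}^2
\end{equation}
for arbitrary complex numbers $\beta_\fb$. If $\chi\in\cG$ has conductor $\fa$, then $\chi\chi_\fa$ has order at most two and is unramified outside $S$. There are only finitely many such characters, and each can be absorbed into $\beta_\fb$. Hence \eqref{large-sieve} remains true when the outer sum runs over the $\chi\in\cG$ with $C(\chi)\leq X$.

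For $\chi\neq1$, the argument of Lemma~\ref{afe} applied to $L(s,\chi)^2$ gives
\[
L(1/2,\chi)^2=2\sum_{\fn}\frac{\tau(\fn)\chi(\fn)}{N\fn^{1/2}}\cdot\frac1{2\pi i}\int_{(1)}\frac{\gamma(1/2+s)^2}{\gamma(1/2)^2}\left(\frac{C(\chi)}{N\fn}\right)^{s}e^{s^2}\frac{ds}s,
\]
where $\tau$ is the divisor function of $E$. Moving the contour to the right shows that the terms with $N\fn>X^{1+\e}$ contribute $O(1)$. In the other terms we move it to $\Re(s)=\e$, and obtain
\[
\abs{L(1/2,\chi)}^2\ll1+X^\e\int_\R\Big|\sum_{N\fn\leq X^{1+\e}}\frac{\tau(\fn)\chi(\fn)}{N\fn^{1/2+\e+it}}\Big|\,e^{-t^2}\,dt.
\]
Write $\fn=\mathfrak s\,\fd^2\fb$, where $\mathfrak s$ is composed of primes above $S$, the ideals $\fd$ and $\fb$ are prime to $S$, and $\fb$ is squarefree. For fixed $\mathfrak s$, $\fd$ and $t$, the inequality \eqref{large-sieve} shows that the sum over $\fb$, as a function of $\chi$, has Euclidean norm
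\[
\ll N\mathfrak s^{-1/2}N\fd^{-1}X^{1/2+O(\e)}.
\]
The sum of $N\mathfrak s^{-1/2}$ converges, and the sum of $N\fd^{-1}$ is $O(\log X)$. By Minkowski's inequality, $\abs{L(1/2,\chi)}^2$ has Euclidean norm $O(X^{1/2+O(\e)})$, as required.
\end{proof}

\end{document}
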